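# The free field limit and the logarithmic corrections of the four-dimensional Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spin field of the nearest-neighbour Ising model on $\mathbb Z^4$, at the critical point or approaching it from high temperature, converges to the massless or massive Gaussian free field, and we find the exact rate. The critical two-point function is asymptotic to a multiple of $|x|^{-2}$. The fourth Ursell function is asymptotic to $-2/(3B_L)$ times the tree diagram, where $B_L$ is the truncated bubble. The susceptibility diverges as a multiple of $(\beta_c-\beta)^{-1}|\log(\beta_c-\beta)|^{1/3}$. The proofs rest on a mixing property of random currents whose error is smaller than every power of $1/\log L$.

## 1 Introduction

### 1.1 Marginal triviality

Consider the nearest-neighbour ferromagnetic Ising model on $\mathbb Z^4$, at zero field and $\beta\le\beta_c$. Write $G(x,y)=G(y-x)=\langle\sigma_x\sigma_y\rangle_\beta$ and $\Lambda_r=[-r,r]^4\cap\mathbb Z^4$. Let $U_4\le0$ be the fourth Ursell function, and put
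$$\chi=\sum_xG(x),\qquad B_L=\sum_{x\in\Lambda_L}G(x)^2,\qquad \mathcal T(x_1,\dots,x_4)=\sum_w\prod_{i=1}^4G(w,x_i).$$
Aizenman [Aiz82] proved $|U_4|\le2\mathcal T$. Aizenman and Duminil-Copin [AD21] improved this, for points at mutual distances at least $L$ and $L$ below the correlation length, to
$$|U_4|\le C B_L^{-c}\,\mathcal T \tag{1.1}$$
with a small unspecified $c>0$. They deduced that all scaling limits are Gaussian, and left open the covariance of the limit and the true size of the corrections.

Duminil-Copin and Panis [DP24] later proved $G_{\beta_c}(x)\ge c|x|^{-2}/\log|x|$, which misses the infrared bound by a logarithm. The best bounds on the susceptibility have been $c\le(\beta_c-\beta)\chi\le C|\log(\beta_c-\beta)|$ [AG83]. Exact asymptotics are known for weakly coupled $\varphi^4$ models, by renormalization group methods [GK85, HT87, BBS14, ST16]. For the Ising model they are stated as conjectures in [Pan24, Pan26].

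### 1.2 Statement of the main results

Let $\mathcal G_m$ be the Green function of $-\Delta+m^2$ on $\mathbb R^4$, and let $|x|$ be the Euclidean norm.

**Theorem 1.1 (Two-point function).** *There is $A\in(0,\infty)$ such that, with $m(\beta)^2=A/\chi(\beta)$,*
$$\lim_{|x|\to\infty}\ \sup_{\beta\le\beta_c}\ |x|^2\,\big|G_\beta(x)-A\,\mathcal G_{m(\beta)}(x)\big|=0 .$$
*In particular $G_{\beta_c}(x)\sim A/(4\pi^2|x|^2)$ and $B_L(\beta_c)\sim A^2\log L/(8\pi^2)$.*

**Theorem 1.2 (Sharp tree diagram bound).** *Let $\beta=\beta_c$. For points at mutual distances at least $L$, inequality (1.1) holds with $c=1$. If the mutual distances lie in $[L/\log L,L]$, then*
$$U_4=-\frac{2+O((\log L)^{-1/3})}{3B_L}\,\mathcal T .$$

For $f\in C_0(\mathbb R^4)$ put $T_{f,L}=L^{-3}\sum_xf(x/L)\sigma_x$.

**Theorem 1.3 (Free field limit).** *Let $L\to\infty$ and $\beta=\beta(L)\le\beta_c$, with $L\,m(\beta)\to m\in[0,\infty)$. The variables $T_{f,L}$ converge jointly in law to the Gaussian free field with covariance $A\mathcal G_m$. Each moment deviates from Wick's law by $O(1/\log L)$. At $\beta_c$, the fourth cumulant of $T_{f,L}$ is*
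$$-\frac{16\pi^2A^2}{3\log L}\Big(\int(\mathcal G_0*f)^4+o(1)\Big).$$

Let $\xi_2^2=(8\chi)^{-1}\sum_x|x|^2G(x)$. The renormalized coupling constant is $g=\chi^{-2}\xi_2^{-4}\sum_{x,y,z}|U_4(0,x,y,z)|$.

**Theorem 1.4 (Logarithmic corrections).** *There is $A'\in(0,\infty)$ such that, as $\beta\uparrow\beta_c$,*
$$\chi\sim A'\,\frac{|\log(\beta_c-\beta)|^{1/3}}{\beta_c-\beta},\qquad \xi_2^2\sim\frac{\chi}{A},\qquad g\sim\frac{16\pi^2}{3\log\xi_2}.$$

We treat only the Ising model; the $\varphi^4$ models of [AD21] are not covered. The exponent $1/6$ of the correlation length is obtained for $\xi_2$, not for the rate of exponential decay.

### 1.3 The random walk perspective

The following picture guides the proof but is not used in it. The function $|U_4|/2$ is the weight of configurations in which two random current clusters meet. Let $v$ be the weight of a meeting point. Two legs issued from one point then interact, on scales which add $dB$ to the bubble, with probability $v\,dB$.

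The derivative $\partial_\beta G$ involves two legs which avoid each other. Their avoidance probability $q$ should obey $dq=-qv\,dB$. A meeting point has four legs, and five pairs of them matter, four at half strength. This gives $dv=-3v^2dB$, hence $v\sim1/(3B)$ and $q\approx B^{-1/3}$. An interaction located at one point does not affect the diffusion constant. That constant therefore changes only at order $v^2$, which is summable over the scales.

The cutting identity (3.2) is that of [AD21], where it is also suggested that higher moments would improve the mixing estimate. Section 4 is modelled on intersections of random walks [Law91]. The use of $\beta$ as a flow parameter goes back to [Aiz82]; see also [Pan24, DMPS26]. Hutchcroft's analysis of long-range percolation [Hut25] likewise extracts logarithmic corrections from asymptotic differential equations. In three dimensions there is related recent work on isotropy [Qiu26], and by Huang on a one-bubble inequality and the factorization of close pairs (see [LMX26]). We do not use these three-dimensional results.

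**Organization of the proof.** We first obtain mixing and an upper bound of the right order on intersection probabilities, without knowing the size of $G$. These imply that the interaction is local, and Theorem 1.1 follows. With $G$ known, we compute the coefficient 3.

**Organization of the article.** Section 2 collects the tools. Sections 3, 4 and 5 treat mixing, intersections and locality. Section 6 proves Theorem 1.1, and Section 7 the other theorems. Three auxiliary lemmas are proved in the Appendix.

## 2 The two-point function and random currents

### 2.1 Known bounds and regular scales

Put $\bar G(x)=(1+|x|)^{-2}$, $\chi_r=\sum_{\Lambda_r}G$ and $\mathrm{Ann}(r,r')=\Lambda_{r'}\setminus\Lambda_r$. Let $L(\beta)$ be the sharp length of [DP24], with $L(\beta_c)=\infty$. For $\beta_c/2\le\beta\le\beta_c$,
$$G(x)\le C\bar G(x)e^{-c|x|/L(\beta)},\qquad G(x)\ge \frac{c\,\bar G(x)}{\log(2+|x|)}\ \text{ on }\Lambda_{L(\beta)}, \tag{2.1}$$
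$$|G(x)-G(y)|\le C|x-y|\,|x|^{-3}\quad\text{if }|x-y|\le|x|/2, \tag{2.2}$$
$$\chi_s/s^2\le C\chi_r/r^2\ \ (s\ge r\ge1),\qquad G(y)\le G(x)\ \text{ if }\|y\|_\infty\ge4\|x\|_\infty, \tag{2.3}$$
$$\partial_\beta\chi\ge c\chi^2/\log\chi\qquad(\beta<\beta_c). \tag{2.4}$$
The first two lines are in [DP24, §1], the third is in [AD21, §5], and the last is from [AG83]. They imply
$$cL(\beta)^2/\log L(\beta)\le\chi\le CL(\beta)^2,\qquad L(\beta)\le C(\beta_c-\beta)^{-1/2}|\log(\beta_c-\beta)|. \tag{2.5}$$
We also use Griffiths' inequalities, the bound of correlations by Wick's formula [New75], and the fact that $|U_4|$ increases with each coupling [CJN23]. Sums over the lattice are estimated with
$$\bar G(y-w)\bar G(w-z)\le C\bar G(y-z)\,[\bar G(y-w)+\bar G(w-z)]. \tag{2.6}$$

Throughout, $L\le L(\beta)$ is large, $\kappa=10^{-3}$, and
$$\ell=\log L,\quad R_0=e^{\ell^\kappa},\quad R=e^{\ell^{4\kappa}},\quad R_1=e^{\ell^{6\kappa}},\quad\delta=\ell^{-1+8\kappa}.$$
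The radii of boxes and annuli lie in $[L^{1/4},L]$, and we ignore rounding. The letter $\varepsilon$ denotes a *negligible* quantity, meaning one that is $O(\ell^{-M})$ for every $M$, uniformly in all other parameters.

Call $x$ *admissible* if $G(x)\ge e^{-\ell^{\kappa/2}}\bar G(x)$. Every point of $\Lambda_L$ is admissible. For admissible $x$ and $|u|\le|x|R_0^{-c}$, (2.2) gives $G(u,x)=(1+\varepsilon)G(x)$. We make this replacement without comment.

The function $Z(r)=\min_{1\le s\le r}\chi_s/s^2$ is non-increasing, and lies in $[c/\ell,C]$ for $r\le L$. By (2.3), $G(x)\le CZ(r)\bar G(x)$ for $|x|\ge r/10$. Call $[r,r']$ *regular* if $G(x)\asymp Z(r)\bar G(x)$ for $r/10\le|x|\le10r'$.

This holds whenever $Z(r)\le2Z(C_0r')$, with $C_0$ a large constant. Indeed, most of $\chi_{C_0|x|/10}$ then comes from outside $\Lambda_{4|x|}$, where $G\le G(x)$. Hence *among intervals of large aspect ratio and bounded overlap, at most $C\log\ell$ fail to be regular*.

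### 2.2 Currents and the switching lemma

Let $J=(J_e)$ be couplings with $0\le J\le\beta$. A *current* assigns to each edge $e$ a finite set of points of $[0,J_e]$, called *units*, and is viewed as a multigraph. Its *sources* are its vertices of odd degree.

Let $\mu_J^S$ be the Poisson law of unit intensity restricted to source set $S$, scaled so that $\mu_J^\emptyset$ has mass one. The mass of $\mu_J^S$ is $\langle\sigma_S\rangle_J$, and $\mathbf P_J^S$ is its normalization. Several superscripts indicate independent currents. We omit $J$ when $J\equiv\beta$. Identities are derived in finite volume and pass to the limit as in [ADS15, AD21].

Let $n,n'$ have couplings $J\le J'$. A unit on $e$ is a *$J$-unit* if it lies in $[0,J_e]$. Let $\mathcal K$ be a set of $J$-units, determined by $n+n'$, whose odd vertices form a fixed set $S''$. The *switching lemma* [Aiz82, ADS15] states that moving each unit of $\mathcal K$ to the other current maps $\mu_J^S\otimes\mu_{J'}^{S'}$ to $\mu_J^{S\Delta S''}\otimes\mu_{J'}^{S'\Delta S''}$, on the event that $\mathcal K$ is defined.

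The *backbone* of a current [Aiz82, ABF87] is a family of paths pairing its sources, found by exploration. Given the backbone, the current on the unexplored edges is sourceless, and every explored edge touches the backbone. By the chain rule, the weight of backbones from $y$ to $z$ visiting $w_1,\dots,w_k$ in this order is at most $G(y,w_1)\cdots G(w_k,z)$. For several paths these bounds multiply.

### 2.3 Clusters and Ursell's function

For a pair of currents, $\mathbf C$ is the union of the clusters of the sources in their sum. Let $\mathbf C(y,z)$ denote this set under $\mathbf P^{yz,\emptyset}$. Switching gives
$$\mu^{yz,\emptyset}[1_{w\in\mathbf C}F(\mathbf C)]=\mu^{wy,wz}[F(\mathbf C)]. \tag{2.7}$$
Define $\Phi_J(a,b;x,y)=\mu_J^{ax,by}[a\not\leftrightarrow b]$. Let $J[\tau,D]$ be the couplings obtained from $J$ by multiplying each spin of $D$ by $1-\tau$. The following identities are standard [Aiz82], the last one for $x\ne y$:
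$$\Phi_J(a,b;x,y)=G_J(a,x)G_J(b,y)-\tfrac12|U_{4,J}(a,b,x,y)|, \tag{2.8}$$
$$\langle\sigma_x\sigma_y;\sigma_a\sigma_b\rangle_J=\Phi_J(a,b;x,y)+\Phi_J(a,b;y,x), \tag{2.9}$$
$$\tfrac12|U_{4,J}(x,y,z,z')|=\mu_J^{zz',\emptyset}\big[G_J(x,y)-G_{J[1,\mathbf C]}(x,y)\big]. \tag{2.10}$$

For independent clusters $\mathbf C_i=\mathbf C(y_i,z_i)$ write
$$H_i(D)=\mathbb P[\mathbf C_i\cap D\ne\emptyset],\quad h_i(w)=H_i(\{w\})=\frac{G(y_i,w)G(w,z_i)}{G(y_i,z_i)},\quad\mathcal I_{ik}=\mathbb P[\mathbf C_i\cap\mathbf C_k\ne\emptyset].$$

**Lemma 2.1 (Monotonicity).** *Let $\mathbf C$ be sampled under $\mathbf P^{y_1z_1,y_2z_2}$. Put $\Phi_J=\Phi_J(y_1,y_2;z_1,z_2)$ and $P_J=G_J(y_1,z_1)G_J(y_2,z_2)$.*

*(a) $H_1(D)\le\mathbf P[\mathbf C\cap D\neq\emptyset]\le H_1(D)+H_2(D)$.*

*(b) As a measure, the law of $\mathbf C$ is at least the law of $\mathbf C_1\cup\mathbf C_2$ restricted to $\{\mathbf C_1\cap\mathbf C_2=\emptyset\}$.*

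*(c) Let $J=\beta$ on the edges not touching $D$. Every cluster disjoint from $D$ has at least as much weight under $\mu_J^{y_1z_1,\emptyset}$ as under $\mu^{y_1z_1,\emptyset}$. Moreover*
$$G_J(y_1,z_1)\ge G(y_1,z_1)(1-H_1(D)),\qquad \Phi_J\ge P\,(1-\mathcal I_{12}-H_1(D)-H_2(D)).$$

*(d) $|\Phi_J-\Phi|+|P_J-P|\le CP\sum_w(h_1+h_2)(w)\max_{e\ni w}(\beta-J_e)$.*

## 3 The mixing property

Fix $r<r'$. A pair $\{a,x\}$ is *radial* if $a\in\Lambda_r$ and $x\notin\Lambda_{r'}$ is admissible. We consider the annuli $\mathbb A_k=\mathrm{Ann}(R_0^k,R_0^{k+1})$ contained in $\mathrm{Ann}(rR_0,r'/R_0)$.

**Lemma 3.1 (Crossings).** *Let $J\le J'$, and sample $(n,n')$ from $\mu_J^S\otimes\mu_{J'}^{S'}$, where each of $S,S'$ is empty or radial. Outside an event of measure $R_0^{-c}\langle\sigma_S\rangle\langle\sigma_{S'}\rangle$, the following hold for every $k$.*

*(i) No backbone, run from its inner source, crosses $\mathbb A_k$ inwards.*

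*(ii) Every path of $J$-units of $n+n'$ crossing $\mathbb A_k$ is connected to a backbone by $J$-units within $\mathbb A_k$. A crossing made by a single current meets that current's backbone.*

*Suppose instead that $S'=\emptyset$ and $S=\{u,x\}$.*

*(iii) The event that $J$-units cross some $\mathbb A_k$ has measure at most $R_0^{-c}G(u,x)$ if $S\subset\Lambda_r$. It has measure at most $R_0^{-c}[G(u,x)+r'^2\bar G(u)\bar G(x)]$ if $S\cap\Lambda_{r'}=\emptyset$.*

Call the pair *tame* if (i) and (ii) hold. For a tame pair with $J=J'$, a vertex of $\mathbf C$ in $\mathbb A_k$ is joined to a backbone within $\mathbb A_{k-1}\cup\mathbb A_k\cup\mathbb A_{k+1}$. Thus $\mathbf C\cap\Lambda_s$ consists of the vertices joined to an inner source within $\Lambda_{sR_0^5}$. Likewise $\mathbf C\setminus\Lambda_s$ consists of those joined to an outer source outside $\Lambda_{s/R_0^5}$. So the next theorem applies to these two sets as well.

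**Theorem 3.2 (Mixing).** *Let $r'\ge r\sqrt R$. Let $F,F'$ take values in $[0,1]$ and depend on the current inside $\Lambda_r$ and outside $\Lambda_{r'}$ respectively. For radial pairs $\{a,x\}$ and $\{a',x'\}$,*
$$\mathbf E^{ax}[FF']=\mathbf E^{ax'}[F]\,\mathbf E^{a'x}[F']+\varepsilon. \tag{3.1}$$
*Also $\mathbf E^\emptyset_J[FF']=\mathbf E_J^\emptyset[F]\mathbf E_J^\emptyset[F']+\varepsilon$. Up to $\varepsilon$, the first factor depends on $J$ only inside $\Lambda_{r'}$, and the second only outside $\Lambda_r$.*

The theorem extends to several independent currents, by applying it to one at a time.

*Proof.* For the sourceless statements, take two sourceless currents with couplings $J\le J'$. By Lemma 3.1 we may assume that no $\mathbb A_k$ is crossed by $J$-units. If $J=J'$ in $\Lambda_{r'}$, switch the clusters meeting $\Lambda_r$. This exchanges the inner parts and fixes the outer parts. Taking $J'=J$ gives the factorization. Taking $J'=\beta$ off $\Lambda_{r'}$ gives the claim on the first factor. The second factor is symmetric.

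For (3.1), fix $M$, and put $\lambda=\ell^{-\kappa}$ and $K=\lceil M\lambda^{-1}\log\ell\rceil$. Between $r$ and $r'$ place $2K$ disjoint annuli, or *windows*, of aspect ratio $R_0^{20}$. Near the middle of window $j$ choose $s$ with $[s\ell^{-10},s]$ regular. Let $D_j=\mathrm{Ann}(s\ell^{-10},s)$, $\Sigma_j=\sum_{D_j}G$ and $\nu_j(u)=G(u)/\Sigma_j$.

Add a sourceless current $n'$ to the current $n$, and put $X_j=|\mathbf C\cap D_j|/\Sigma_j$. Let $X_j'$ be defined in the same way, counting instead the points of $D_j$ joined within the window to its outer boundary. Then
$$\mathbf N_j(n)=\mathbf E_{n'}[\min(X_j',1/\lambda)]$$
depends only on $n$ in window $j$. For a tame pair, $X_j'=X_j$. By Lemma A.1 the truncation changes the mean by $\varepsilon$. So $\mathbf N_j$ and $\mathbf E_{n'}X_j$ differ by $\varepsilon$ in $L^1$.

Let $a$ and $F$ be located inside window $j$, and $F'$ outside it. We claim that
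$$\mathbf E^{ax}[F\,\mathbf N_jF']=\sum_{u\in D_j}\nu_j(u)\,\mathbf E^{au}[F]\,\mathbf E^{ux}[F']+\varepsilon. \tag{3.2}$$
Fix $u\in D_j$. Suppose that $n+n'$ contains a set $\mathcal K$ with odd vertices $\{u,x\}$, having every unit outside the window and none inside it. Switching $\mathcal K$ turns $F(n)F'(n)$ under $\mu^{ax,\emptyset}$ into $F(n)F'(n')$ under $\mu^{au,ux}$.

By (2.7) it remains to see that $\mathcal K$ exists under $\mathbf P^{au,ux}$ with probability $1-\varepsilon$. By Lemma 3.1(iii), we may assume that $n$ does not cross the outer part of the window and that $n'$ does not cross the inner part. Take for $\mathcal K$ the clusters of $n$ meeting the outside, together with the clusters of $n'$ missing the inside. This proves (3.2).

Use the first $K$ windows, numbered outwards, and put $\Pi_j=\prod_{j<i\le K}(1-\lambda\mathbf N_i)\in[0,1]$. By (3.2) and downward induction,
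$$\mathbf E^{ux}[\Pi_j]=(1-\lambda)^{K-j}+\varepsilon$$
for every $u$ inside window $j+1$. The errors grow by at most $K(1+\lambda)^K$, a fixed power of $\ell$. Since $1=\Pi_0+\sum_j\lambda\mathbf N_j\Pi_j$,
$$\mathbf E^{ax}[FF']=\sum_{j,u}\lambda\nu_j(u)\,\mathbf E^{au}[F]\,\mathbf E^{ux}[F'\Pi_j]+O(\ell^{-M}). \tag{3.3}$$
With $F'=1$, this shows that $\mathbf E^{ax}[F]$ is independent of $x$ up to $O(\ell^{-M})$.

Now write (3.3) for the last $K$ windows. Each $u$ lies beyond the first $K$, so $\mathbf E^{au}[F]$ may be replaced by $\mathbf E^{ax'}[F]$. The remaining sum does not depend on $a$. The case $F=1$ identifies it as $\mathbf E^{a'x}[F']$. As $M$ is arbitrary, (3.1) follows. $\square$

## 4 The intersection probability

Let $\mathbb E$ refer to four independent currents with sources $\{0,Le_i\}$. Let $T$ be the intersection of the clusters of $0$ in $n_1+n_2$ and in $n_3+n_4$. For $r\le L/R$ put
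$$\theta(r)=\mathbb E\big[1/|T\cap\Lambda_r|\big].$$
By mixing, the law of $T\cap\Lambda_r$ changes by $\varepsilon$ if the outer sources are replaced by any admissible points outside $\Lambda_{rR}$.

**Proposition 4.1.** *For $L^{1/2}\le r\le L/R$ we have $\theta(r)\le C/(Z(r)^2\ell)$.*

We first draw the consequences. Let $T=\mathbf C_1\cap\mathbf C_2$ for two independent clusters. By (2.7), for every set $S$,
$$\mathbb E\big[|T\cap S|\,F\big]=\sum_{w\in S}h_1(w)h_2(w)\,\mathbb E_w[F], \tag{4.1}$$
where $\mathbb E_w$ refers to four currents joining $w$ to the four sources. Taking $F=1/|T|$ gives
$$\mathcal I_{12}\le\sum_wh_1(w)h_2(w)\big(\theta(r)+\varepsilon+1[w\text{ is exceptional}]\big). \tag{4.2}$$
Here $w$ is *exceptional* if, seen from $w$, some source lies in $\Lambda_{rR}$ or is not admissible.

Suppose the four sources have mutual distances in $[d,d']$, with $d/R^2\ge L^{1/2}$ and $[d/R^2,d']$ regular. Take $r=d/R^2$ in (4.2). By (2.6) the exceptional terms are negligible, and
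$$\mathcal I_{12}\le C\log(2d'/d)/\ell. \tag{4.3}$$

*Proof of Proposition 4.1.* Let $r_k=r_0R^k$, with $[r_0,r_4]$ regular, and put $\mathsf b=Z(r_0)^2\log R$. We claim that
$$\theta(r_3)\le\theta(r_0)-c\min\big(\mathsf b\,\theta(r_0)^2,\ 1/\mathsf b\big)+\varepsilon. \tag{4.4}$$

Assume this, and divide $[L^{1/4},r]$ into at least $c\ell/\log R$ such steps. We may suppose $\theta(r)\ge1/\ell$, which absorbs $\varepsilon$. At most $C\log\ell$ steps are irregular. At most $C\log R$ steps have $\mathsf b\,\theta(r_0)\ge1$, since each lowers $\theta\le1$ by $c/\log R$. Every other step increases $1/\theta$ by $c\,\mathsf b\ge cZ(r)^2\log R$. This gives the proposition.

To prove (4.4), let $S=\mathrm{Ann}(r_2,r_3)$. For $\lambda>0$ put $\psi(n)=(1-e^{-\lambda n})/n$ and $\Psi_k=\mathbb E\,\psi(|T\cap\Lambda_{r_k}|)$. Since $\frac1{n+n'}\le\frac1n-\frac{e^{-\lambda n}}n(1-e^{-\lambda n'})$, mixing gives
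$$\theta(r_3)\le\theta(r_0)-(\theta(r_0)-\Psi_0)\,\mathbb E\big[1-e^{-\lambda|T\cap S|}\big]+\varepsilon. \tag{4.5}$$

The last expectation is the probability that $T\cap S$ meets an independent Bernoulli set of sites. By Lemma 2.1(a), it decreases if the sources of $n_2$ and $n_4$ are removed. By (4.1) it is therefore at least $\sum_wh_1h_2\,\mathbb E_w\psi(|T\cap S|)$, summed over those $w$ with $w+\Lambda_{r_1}\subset S$. For these points $\sum h_1h_2\ge c\,\mathsf b$.

Fix such a $w$. Put $n_k=|T\cap(w+\Lambda_{r_k})|$, $S'=S\setminus(w+\Lambda_{r_1})$ and $n'=|T\cap S'|$. Then
$$\psi(n_1+n')\ge\psi(n_1)-\psi(n_0)(1-e^{-\lambda n'}),$$
and $n_0,n'$ are independent up to $\varepsilon$.

By Lemma 2.1(a), $\mathbb E_w[1-e^{-\lambda n'}]$ is at most a sum of four similar terms, each involving two independent clusters $\mathbf C(w,\cdot)$. Apply (4.1) to each. Points within distance $r_0$ of the boundary of $S'$ contribute $\varepsilon$. By (2.6), the others contribute at most $C\mathsf b\Psi_0+\varepsilon$. Hence
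$$\mathbb E\big[1-e^{-\lambda|T\cap S|}\big]\ge c\,\mathsf b\,(\Psi_1-C_1\mathsf b\Psi_0^2)-\varepsilon. \tag{4.6}$$

Choose $\lambda$ so that $\Psi_0=\min(\theta(r_0)/2,\ 1/(4C_1\mathsf b))$. If $\Psi_1\ge\Psi_0/2$, then (4.5) and (4.6) give (4.4). Otherwise, since $e^{-\lambda n}/n$ is decreasing,
$$\theta(r_1)\le\Psi_1+\theta(r_0)-\Psi_0\le\theta(r_0)-\Psi_0/2,$$
which again gives (4.4). $\square$

## 5 Locality of the interaction

### 5.1 Factorization

Call $r$ *good* if $[r/R^3,rR_1R^2]$ is regular and contained in $[L^{1/2},L/R]$. Fix a good $r$, and put $\rho=rR_1$ and $u_i=re_i$.

Take $\mathbf a=(a_1,\dots,a_4)$ in $\Lambda_r$, admissible points $\mathbf x=(x_1,\dots,x_4)$ outside $\Lambda_{\rho}$, and $\tau\in[0,1]$. Let $D$ be a finite set disjoint from $\Lambda_{\rho+1}$, and let $J^0\le\beta$ equal $\beta$ on the edges not touching $D$. Define
$$W(\mathbf a,\mathbf x)=\frac{\mathbf E^{a_3x_3,a_4x_4}\big[\vartheta\,\Phi_{J^0[\tau,\mathbf C]}(a_1,a_2;x_1,x_2)\big]}{G(a_1,x_1)G(a_2,x_2)} .$$
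We use two choices of $\mathbf a$. For $\mathbf a=(0,b,0,0)$ with $b\sim0$, take $\vartheta=1-\tau1_{b\in\mathbf C}$. For $\mathbf a=\mathbf u$, take $\vartheta=1$.

Put $\eta(\mathbf x)=1-W(\mathbf u,\mathbf x)$. By Lemma 2.1(a,c), with $\mathbf C_i=\mathbf C(u_i,x_i)$,
$$0\le\eta(\mathbf x)\le\mathcal I_{12}+\sum_{i\le2<k}\mathcal I_{ik}+H_1(D)+H_2(D). \tag{5.1}$$
The middle sum may be dropped when $\tau=0$.

**Proposition 5.1.** *There is $p_b(\tau)\ge0$, independent of $\mathbf x$ and $J^0$, such that*
$$W((0,b,0,0),\mathbf x)=p_b(\tau)\big(1-\eta(\mathbf x)+O(\delta\,\eta(\mathbf x))\big)+\varepsilon .$$

*Proof.* **Step 1: a product of local events.** Condition on $\mathbf C$ and put $J=J^0[\tau,\mathbf C]$. For $i=1,2$, take independent currents $n_i\sim\mathbf P^{a_ix_i}$ and $n_i^0\sim\mathbf P_J^\emptyset$. Let $m_i$ be the set of $J$-units of their sum. We use the annuli $\mathbb A_k$ between $r$ and $\rho$, and order paths by a fixed rule.

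Let $w_k$ be the starting point of the first path of $m_i$ that crosses $\mathbb A_k$. The $k$-th *piece* is the first path of $m_i$ from $w_k$ to $w_{k+1}$ within $\mathbb A_{k-1}\cup\dots\cup\mathbb A_{k+2}$. An initial piece joins $a_i$ to the first $w_k$, and a final piece joins the last $w_k$ to $x_i$. These two are confined in the same way, except that they may use the whole inner, respectively outer, region.

Let $\tilde n_i$ be obtained from $n_i^0$ by switching the symmetric difference of the pieces that exist. If all pieces exist, that set has odd vertices $\{a_i,x_i\}$. The switched pair then has law $\mu_J^{a_ix_i}\otimes\mu^\emptyset/G(a_i,x_i)$, restricted to the same event. Under this measure all pieces exist whenever the pair is tame, because each $w_k$ is joined to the backbone within $\mathbb A_k$.

Let $\mathcal J_k$ be the event that a crossing of $\mathbb A_k$ by $\tilde n_1$ and a crossing of $\mathbb A_k$ by $\tilde n_2$ are connected in $\tilde n_1+\tilde n_2$, within the annuli of indices $k-10,\dots,k+10$. Near the two ends of the range, include the whole inner or outer region.

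If $(\tilde n_1,\tilde n_2)$ is tame, then $a_1\leftrightarrow a_2$ if and only if some $\mathcal J_k$ occurs. Indeed, each single-current crossing meets its own backbone, which gives one direction. Conversely, cut a path between the two backbones each time it completes a crossing of an annulus. Every segment is locally joined to a backbone. So some two consecutive segments link the two backbones within six annuli, and property (i) then gives $\mathcal J_k$.

Group the indices $k$ into blocks $0,\dots,N$, where $N=\lfloor\ell^\kappa\rfloor$ and each block has aspect ratio at least $R^4$. Let $\xi_j$ indicate that all pieces of block $j$ exist and that no $\mathcal J_k$ of that block occurs. Include the factor $\vartheta$ in $\xi_0$. Averaging over $\mathbf C$ as well, we obtain
$$W(\mathbf a,\mathbf x)=\mathbb E[\xi_0\cdots\xi_N]+\varepsilon .$$

Apply Theorem 3.2 first to $n_i$ and $n_i^0$ given $\mathbf C$, and then to the two currents defining $\mathbf C$. Up to $\varepsilon$:

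- the families $(\xi_i)_{i<j}$ and $(\xi_i)_{i>j}$ are independent;
- the law of $(\xi_i)_{i<N}$ does not depend on $\mathbf x$ or $J^0$;
- the law of $(\xi_i)_{i>0}$ does not depend on $\mathbf a$.

**Step 2: expansion to second order.** Let $P_j=\mathbb E[\xi_0\cdots\xi_j]$, and let $P_j'$ be the same quantity for $\mathbf a=\mathbf u$. Taking $x_i=\rho Re_i$ and $D=\emptyset$ in (5.1), and using (4.3), gives $P_{N-1}'\ge1-\delta$. Hence $\mathbb E[1-\xi_j]\le\delta+\varepsilon$ for $0<j<N$. Similarly $\mathbb E[1-\xi_N]\le\eta(\mathbf x)+\varepsilon$.

It follows that $P_j\ge P_{j-1}-\delta P_{j-2}-\varepsilon$ for $2\le j<N$. So the inequality $P_{j-1}\le2P_j+\varepsilon$, once true, persists for larger $j$. If it has failed up to $N/2$, then $P_{N/2}\le2^{-N/2}$ is negligible. In either case $P_{N-4}$ and $P_{N-3}$ equal $P_{N-1}(1+O(\delta))+\varepsilon$.

Put $\omega=\mathbb E[\xi_{N-1}(1-\xi_N)]$. In $\mathbb E[\xi_0\cdots\xi_{N-1}(1-\xi_N)]$, replace $\xi_{N-2}$ by $1$. The result factorizes as $P_{N-3}\,\omega$. The error is at most
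$$\mathbb E[\xi_0\cdots\xi_{N-4}(1-\xi_{N-2})(1-\xi_N)]\le P_{N-4}\,\delta\eta+\varepsilon.$$
Therefore
$$W=P_{N-1}-P_{N-3}\,\omega+O(P_{N-1}\delta\eta)+\varepsilon,\qquad 1-\eta=P'_{N-1}-P'_{N-3}\,\omega+O(\delta\eta)+\varepsilon,$$
with the same $\omega$. Eliminating $\omega$ proves the claim, with
$$p_b=P_{N-1}+P_{N-3}(1-P'_{N-1})/P'_{N-3}.\qquad\square$$

### 5.2 The vertex

Define
$$\phi(\tau)=2\beta\sum_{b\sim0}p_b(\tau),\qquad v(\tau)=\int_0^\tau\phi,\qquad v=v(1).$$

**Proposition 5.2.** *Let $x_1\ne x_2$ and $x_3,x_4$ be any points. Let $J^0$ equal $\beta$ on the edges not touching a finite set $D$. Then*
$$\mu^{x_3x_4,\emptyset}\big[(G_{J^0}-G_{J^0[\tau,\mathbf C]})(x_1,x_2)\big]=\sum_a\big(v(\tau)+O(v\eta_a)+\varepsilon+O(1_{a\text{ exc}})\big)\prod_iG(a,x_i).$$
*Here $\eta_a$ is the right side of (5.1), centred at $a$ and summed over the two orders of $x_1,x_2$. The point $a$ is exceptional if, seen from $a$, a point of $D$ or a source lies in $\Lambda_{\rho+1}$, or a source is not admissible. Moreover $v\le C/(Z(r)^2\ell)$.*

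For $D=\emptyset$ and $\tau=1$, the left side is $|U_4|/2$, by (2.10).

*Proof.* With $J=J^0[\tau,\mathbf C]$,
$$-\partial_\tau G_J(x_1,x_2)=\sum_{a\in\mathbf C}\sum_{b\sim a}J^0_{ab}\,(1-\tau1_{b\in\mathbf C})\,\langle\sigma_{x_1}\sigma_{x_2};\sigma_a\sigma_b\rangle_J .$$
Use (2.9), and then (2.7) at $a$. The term of each $a$ lies between $0$ and $C\prod_iG(a,x_i)$. If $a$ is not exceptional, Proposition 5.1 evaluates it as $(\phi(\tau)(1+O(\eta_a))+\varepsilon)\prod_iG(a,x_i)$. Now integrate in $\tau$.

For the last claim take $x_i=se_i$ with $s=\rho R$, and keep only the terms $a\in\Lambda_{s/2}$. For these, $\eta_a\le\delta$ by (4.3). Thus $|U_4|\ge c(v-\varepsilon)Z(r)^4s^{-4}$. On the other hand, (2.8), Lemma 2.1(c) and (4.3) give $|U_4|\le CZ(r)^2s^{-4}/\ell$. $\square$

## 6 Asymptotics of the two-point function

In this section $\beta<\beta_c$ is close to $\beta_c$, and $L=L(\beta)$.

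**Proposition 6.1 (Flow equation).** *There is $\gamma=\gamma(\beta)\ge c/\ell$ such that*
$$\|\partial_\beta G-\gamma\,G*G\|_1\le C\delta^2\gamma\chi^2. \tag{6.1}$$
*Moreover*
$$\partial_\beta G\le(1+C\delta)\gamma\,G*G+E, \tag{6.2}$$
*where $0\le E\le C\,G*G$, $\|E\|_1\le\varepsilon\chi^2$, and $E(x)\le\varepsilon$ for $|x|\ge L/R$.*

### 6.1 Proof of Theorem 1.1

Use $t=\log\chi\asymp\ell$ as time, and put $\pi=G/\chi$. By (6.1),
$$\dot\pi=\pi*\pi-\pi+\mathcal E,\qquad\|\mathcal E\|_1\le C\delta^2. \tag{6.3}$$

**Moments.** Let $M_k=\sum_xx_1^{2k}\pi(x)$ and $K=M_1/\chi$. The infrared bound gives $K\ge c$. By Cauchy–Schwarz, (2.1) and (2.5), the term $E$ contributes $\varepsilon\chi^k$ to $\dot M_k$. So (6.2) gives
$$\dot M_k\le(1+C\delta)M_k+C_k\sum_{0<j<k}M_jM_{k-j}+\varepsilon\chi^k .$$
Let $\bar K$ be the running maximum of $K$ from a fixed large time. The function $(\chi\bar K)^k$ grows at exponential rate at least $k$. Induction on $k\ge2$ therefore gives $M_k\le C_k(\chi\bar K)^k$.

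The same bounds give $\sum x_1^8|\mathcal E|\le C(\chi\bar K)^4$. By (6.3) and Hölder's inequality,
$$|\dot K|=\chi^{-1}\Big|\sum x_1^2\mathcal E\Big|\le C\delta^{3/2}\bar K\le Ct^{-5/4}\bar K .$$
This is integrable in $t$. Hence $K$ converges to a limit in $(0,\infty)$, which we denote by $2/A$. In particular $\xi_2^2=M_1/2\sim\chi/A$.

**Distances of order $\sqrt\chi$.** Fix $k\in\mathbb R^4$ and $T>0$. Let $f$ be the Fourier transform of $\pi$ at the fixed frequency $ke^{-t/2}$, viewed as a function of time on $[t-T,t]$. By lattice symmetry and the moment bounds,
$$f(t-T)=1-e^{-T}(|k|^2/A+o(1))+O(e^{-2T}|k|^4).$$
By (6.3), $\dot f=f^2-f+O(\delta^2)$. The unperturbed equation multiplies $1/f-1$ by $e^T$. Letting $t\to\infty$ and then $T\to\infty$ gives $f(t)\to(1+|k|^2/A)^{-1}$.

So $\pi$, rescaled by $\sqrt\chi$, converges weakly to the density $A\mathcal G_{\sqrt A}$. By the equicontinuity in (2.2), the theorem follows when $|x|/\sqrt\chi$ stays in a compact subset of $(0,\infty)$.

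**Other distances.** For $|x|\gg\sqrt\chi$, both $G$ and $\mathcal G_m$ are $O(\chi|x|^{-4})$, using (2.3) for $G$.

For $|x|\ll\sqrt\chi$, compare with the inverse temperature $\beta'$ at which $\chi=T|x|^2$. At larger $\beta$ we have $G*G(x)\le C\log(\chi/|x|^2)$. While $|x|\ge L/R$, (6.2) therefore gives $\partial_tG(x)\le C\chi^{-1}\log(\chi/|x|^2)$. When $|x|<L/R$, use $\partial_tG(x)\le C\ell^2/\chi$ together with $\chi\ge c|x|^2R^2/\ell$. Integrating in $t$,
$$0\le G_\beta(x)-G_{\beta'}(x)\le\big(CT^{-1}\log T+o(1)\big)|x|^{-2}$$
for all $\beta\in[\beta',\beta_c]$. The functions $\mathcal G_m$ satisfy the same bound. Let $T\to\infty$. $\square$

### 6.2 Proof of Proposition 6.1

Choose $r$ between $Le^{-\ell^{7\kappa}}$ and $L/(R_1^3R^4)$ such that $[r/R^3,rR_1^3]$ is regular. Both $r$ and $r'=rR_1R^3$ are good. Let $v$ be the vertex at scale $r$, and let $\theta=\theta(r/R^2)$. With $\mathsf b=CZ(r)^2\ell^{7\kappa}$ we have
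$$G*G(y)\le\mathsf b\ \text{ for }|y|\ge r/R,\qquad(\theta+v)\mathsf b\le\delta .$$

All exceptional terms in the sums below are negligible, for the following reasons.

- For a source that is summed over, the non-admissible points and the points of $\Lambda_{L/R}$ carry a negligible fraction of $\chi$, by (2.1) and (2.5).
- For a fixed source, non-admissibility gains a factor $e^{-\ell^{\kappa/2}}$.
- Restricting a sum to the exceptional neighbourhood of a fixed source gains a power of $R$, since that neighbourhood is at least $R$ times smaller than the distances between the fixed sources.

The losses against these gains are only powers of $\ell$.

Put $y_i=r'e_i$. Apply Proposition 5.1 at scale $r'$ with $\tau=0$ and $D=\emptyset$, and write $p_b=p_b(0)$. By (2.8), $\eta=|U_4(y_1,y_2,x,x')|/(2G(y_1,x)G(y_2,x'))$. By (5.1) and (4.2), $\sum_{x,x'}G(x)G(x')\eta\le(\theta\mathsf b+\varepsilon)\chi^2$, the sum being over non-exceptional sources. Thus
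$$\Phi(0,b;x,x')=p_b\Big(G(x)G(x')-\tfrac12|U_4(x,x',y_1,y_2)|\Big)+\mathcal R_1,\qquad\|\mathcal R_1\|_1\le(Cp_b\delta^2+\varepsilon)\chi^2, \tag{6.4}$$
with the norm taken over $(x,x')$.

Next, Proposition 5.2 at scale $r$ gives
$$\tfrac12|U_4(x,x',y_1,y_2)|=v\sum_aG(a,y_1)G(a,y_2)\,G(a,x)G(a,x')+\mathcal R_2. \tag{6.5}$$
To bound $\|\mathcal R_2\|_1$, insert (4.2) into $\eta_a$ and sum over $x,x'$. The term $\mathcal I_{12}$ contributes at most $Cv\theta\mathsf b^2\chi^2$. The term $\mathcal I_{13}$ contributes at most
$$Cv\theta\chi^2\sum_wG(w-u_1)G(w-u_3)\;G*G(y_1-y_2-w)\le(Cv\theta\mathsf b^2+\varepsilon)\chi^2,$$
and the other terms are alike. So $\|\mathcal R_2\|_1\le C\delta^2\chi^2$.

By (2.9),
$$\partial_\beta G(x)=\sum_{x'}\sum_{b\sim0}\Phi(0,b;x+x',x').$$
This summation over $x'$ does not increase the $\ell^1$ norm. It maps $G(a,\cdot)\otimes G(a,\cdot)$ to $G*G$, whatever $a$ is. Hence (6.4) and (6.5) give (6.1), up to $\varepsilon\chi^2$, with
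$$\gamma=\big(1-v\,G*G(y_1-y_2)\big)\sum_bp_b=(1+O(\delta))\sum_bp_b. \tag{6.6}$$
By (2.4), $\gamma\ge c/\ell$, and this absorbs $\varepsilon$.

For non-exceptional sources, Proposition 5.1 gives $\Phi\le(p_b+\varepsilon)G(x)G(x')$. Let $E$ collect the remaining terms, bounded by $\Phi\le CG(x)G(x')$. In these a source lies in $\Lambda_{L/R^4}$ or is not admissible, which gives the stated bounds on $E$ and proves (6.2). $\square$

## 7 The logarithmic corrections

By Theorem 1.1, all intervals of scales below $\sqrt\chi$ are regular, with $Z\asymp1$. At $\beta_c$ every point is admissible, and (4.3) holds for all $d'\ge d\ge L^{2/3}$. Unless stated otherwise, we now take $\beta=\beta_c$.

Let $\mathbf x_s=(se_1,\dots,se_4)$. With $D=\emptyset$, define
$$\phi_s(\tau)=2\beta\sum_{b\sim0}W((0,b,0,0),\mathbf x_s),\qquad v_s(\tau)=\int_0^\tau\phi_s,\qquad v_s=v_s(1),\qquad q_s=\frac{\phi_s(0)}{2\beta}.$$
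These quantities do not involve the auxiliary scale $r$. Take $L=s$. For any good $r$ with $se^{-2\ell^{7\kappa}}\le r\le s/(R_1R^2)$, Proposition 5.1 and (4.3) give
$$\phi_s(\tau)=\phi(\tau)(1+O(\delta))+\varepsilon. \tag{7.1}$$
In particular $v_s\le C/\ell$.

**Proposition 7.1 (One-loop recursion).** *For $s\le s'\le se^{\sqrt\ell}$, with $\ell=\log s$,*
$$\phi_{s'}(\tau)=\phi_s(\tau)\Big(1-\big(4v_s(\tau)+v_s\big)(B_{s'}-B_s)+O(\delta)\Big)+\varepsilon .$$

### 7.1 Proofs of Theorems 1.2–1.4

**Comparison with $\beta<\beta_c$.** Let $\sqrt{\chi(\beta)}/R^2\le s\le\sqrt{\chi(\beta)}/R$. Consider two pairs of sources, each at distance of order $s$. By Lemma 2.1(d), the derivatives of $\Phi$ and of $P$ with respect to the inverse temperature are $O(s^{-2}\log\chi)$. By (2.4), their integrals from $\beta$ to $\beta_c$ are $\varepsilon s^{-4}$.

So $q_s$ and $s^4U_4(\mathbf x_s)$ differ negligibly between $\beta$ and $\beta_c$. Proposition 5.1 at $\beta$, together with (6.6), gives
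$$\gamma(\beta)=q_s(\beta_c)(1+O(\delta)). \tag{7.2}$$
Every large $s$ arises in this way. Hence $q_s\ge c/\ell$.

Lemma 2.1(a,d) also gives $\phi_s(\tau)\ge2\beta(1-\tau)(q_s-C\tau\ell)$, because $\sum_w(h_1+h_2)(h_3+h_4)\le C\ell$ for four clusters issued from $0$ and $b$. Therefore $v_s\ge c\ell^{-3}$. These two lower bounds allow us to absorb $\varepsilon$.

**Solving the recursion.** Put $\Delta B=B_{s'}-B_s=O(\sqrt\ell)$. Integrate Proposition 7.1 over $\tau$, using $\int_0^14v_s(\tau)\phi_s(\tau)\,d\tau=2v_s^2$. Also evaluate it at $\tau=0$. This gives
$$\frac1{v_{s'}}=\frac{1+O(\delta)}{v_s}+3\Delta B,\qquad q_{s'}=q_s\big(1-v_s\Delta B+O(\delta)\big).$$
Iterate with $s_{n+1}=s_n\exp\sqrt{\log s_n}$. Then $\log s_n\asymp n^2$, so the errors $\delta_n\asymp n^{-2+16\kappa}$ are summable. The first relation gives $1/v_{s_n}=O(n^2)$, and then
$$1/v_s=3B_s+O(\ell^{1/2+8\kappa}). \tag{7.3}$$
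By the second relation, $q_sB_s^{1/3}$ changes by a factor $1+O(\delta_n)$ at step $n$. Hence
$$q_sB_s^{1/3}\to q_*\in(0,\infty). \tag{7.4}$$

**Proof of Theorem 1.2.** By Lemma 2.1(c), $|U_4|\le2G(x_1,x_2)G(x_3,x_4)\,\mathcal I_{12}$. Use (4.2) with $r=L^{1/2}$. The exceptional points near $x_1$ contribute at most $CLR^2\prod_{i>1}G(x_1,x_i)$, whereas $\mathcal T\ge cL^2\prod_{i>1}G(x_1,x_i)$. The same holds at the other sources. Since $\theta(r)\le C/B_L$, the first claim follows.

For the second, take $x_1=0$ and apply Proposition 5.2 with $r=L/R_1^2$. The exceptional terms are negligible. By (4.3), $\eta_a\le C\delta+C\ell^{-1}\log(2+|a|/L)$. Thus $|U_4|=2v(1+O(\delta))\mathcal T$. Now use (7.1) and (7.3). $\square$

**Proof of Theorem 1.3.** The covariances converge by Theorem 1.1. Quadruples in $\Lambda_{CL}$ having two points within distance $\sqrt L$ contribute $O(L^{-c})$ to $L^{-12}\sum|U_4|$, by the tree bound. By Theorem 1.2 the others contribute $O(1/\log L)$ at $\beta_c$. By monotonicity of $|U_4|$, the same holds for all $\beta\le\beta_c$.

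Aizenman's inequality [Aiz82, Proposition 12.1] bounds the deviation of each moment from Wick's law by a constant times this sum. Convergence in law follows.

At $\beta_c$, quadruples having two points within distance $CL/\log L$ contribute $o(1/\log L)$. On the others, the second part of Theorem 1.2 applies. So the fourth cumulant is $-\frac{2A^4}{3B_L}\big(\int(\mathcal G_0*f)^4+o(1)\big)$, which is the stated formula. $\square$

**Proof of Theorem 1.4.** The relation $\xi_2^2\sim\chi/A$ was proved in Section 6.1. By (6.1), (7.2) and (7.4),
$$-\partial_\beta\chi^{-1}\sim q_*\Big(\frac{A^2}{16\pi^2}\log\chi\Big)^{-1/3}.$$
Integration gives the asymptotics of $\chi$.

Let $v(\beta)$ be the vertex of Section 6.2. Sum Proposition 5.2 over three of the sources, bounding $\eta_a$ as in that section. This gives $\sum_{x,y,z}|U_4(0,x,y,z)|\sim2v(\beta)\chi^4$.

Apply Proposition 5.2 also to $\mathbf x_s$, at $\beta$ and at $\beta_c$, with $s$ as in (7.2). The two Ursell functions differ by $\varepsilon s^{-4}$, and the two tree diagrams are asymptotically equal. So $v(\beta)\sim v_s\sim1/(3B_s)$. Finally $g\sim2A^2v(\beta)\sim16\pi^2/(3\log\xi_2)$. $\square$

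### 7.2 Proof of Proposition 7.1

Take $r=s/(R_1R^2)$ and $\mathbf x=\mathbf x_{s'}$. By Proposition 5.1 and (7.1), it suffices to show
$$\eta(\mathbf x)=(4v_s(\tau)+v_s)\Delta B+O(\delta). \tag{7.5}$$
Let $\mathbf C_i=\mathbf C(u_i,x_i)$, $1\le i\le4$, be independent, and put $\tilde r=r/R_1^2$. For $i\ne k$, Theorem 1.1 and (2.2) give
$$\sum_wh_ih_k=\Delta B+O(\ell^{6\kappa}),\qquad\sum_wh_ih_k\,\zeta(w)\le C, \tag{7.6}$$
where $\zeta(w)=\ell^{-1/2}+\ell^{-1}\log(2+|w|/s')$.

Points $w$ within distance $r/R$ of one of the eight sources contribute $\varepsilon$ to these sums, and we discard them. For any other $w$, two facts hold.

- By Lemma 3.1(iii), $\mathbf C_i$ comes within distance $2\tilde rR_1$ of $w$ with negligible probability.
- By (4.3), $\mathcal I\le C\zeta(w)$ for any four distinct sources chosen among the eight points and the points $w+\tilde re_i$. The same holds with $w$ itself in place of the latter.

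**Step 1: two intersections.** For distinct pairs $\{i,k\}\ne\{i',k'\}$,
$$\mathbb P[\mathbf C_i\cap\mathbf C_k\ne\emptyset,\ \mathbf C_{i'}\cap\mathbf C_{k'}\ne\emptyset]\le C/\ell. \tag{7.7}$$
For disjoint pairs this follows from independence and (4.3). For the pairs $\{1,2\}$ and $\{1,3\}$, condition on $\mathbf C_3$ and use (4.1) with $F=1_{\mathbf C_1\cap\mathbf C_3\ne\emptyset}/|T|$.

We may assume that $\mathbf C_3$ avoids $w+\Lambda_{\tilde rR_1}$. By mixing, $\mathbb E_wF$ is then at most $\theta(\tilde r)\,\mathbb P_w[\mathbf C_1\cap\mathbf C_3\ne\emptyset]+\varepsilon$. By Lemma 2.1(a), the last probability averages over $\mathbf C_3$ to at most $C\zeta(w)$. Now (7.6) gives (7.7).

**Step 2: one intersection.** Let $J^0$ be obtained from $\beta$ by damping the spins of some of the clusters other than $\mathbf C_i$ and $\mathbf C_k$. Apply Proposition 5.2 at scale $\tilde r$, and average over $J^0$. The mean of $\eta_a$ is at most $C\zeta(a)$, and $a$ is exceptional with negligible probability. By (7.1) and (7.6), for every $\tau'\in[0,1]$,
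$$\mathbb E\,\frac{(G_{J^0}-G_{J^0[\tau',\mathbf C_k]})(u_i,x_i)}{G(u_i,x_i)}=v_s(\tau')\Delta B+O(\delta). \tag{7.8}$$

**Step 3: passing to independent clusters.** Put $P=G(u_1,x_1)G(u_2,x_2)$. We have $\eta=\mathbf E^{u_3x_3,u_4x_4}[F(\mathbf C)]$, where $F(D)=1-\Phi_{\beta[\tau,D]}/P$. By Lemma 2.1(c),
$$0\le F(D)\le\mathcal I_{12}+H_1(D)+H_2(D).$$
By Lemma 2.1(b), the law of $\mathbf C$ is the law of $\mathbf C_3\cup\mathbf C_4$ restricted to $\{\mathbf C_3\cap\mathbf C_4=\emptyset\}$, plus a positive measure $\nu$ of mass $\mathcal I_{34}$. By Lemma 2.1(a) and (7.7), for $i=1,2$,
$$\int H_i\,d\nu\le\mathcal I_{i3}+\mathcal I_{i4}-\mathbb P[\mathbf C_i\cap(\mathbf C_3\cup\mathbf C_4)\ne\emptyset,\ \mathbf C_3\cap\mathbf C_4=\emptyset]\le C/\ell .$$
So $\int F\,d\nu\le C/\ell$.

Let $J=\beta[\tau,\mathbf C_3][\tau,\mathbf C_4]$. By (7.7), the event $\mathbf C_3\cap\mathbf C_4\ne\emptyset$ contributes $O(1/\ell)$ to $\mathbb E[1-\Phi_J/P]$. With $Y_i=1-G_J(u_i,x_i)/G(u_i,x_i)$, identity (2.8) gives
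$$\eta=\mathbb E[Y_1+Y_2-Y_1Y_2]+\frac{\mathbb E|U_{4,J}(u_1,u_2,x_1,x_2)|}{2P}+O(1/\ell). \tag{7.9}$$

**Step 4: evaluation.** Damp $\mathbf C_3$ and then $\mathbf C_4$. Two applications of (7.8) give $\mathbb EY_i=2v_s(\tau)\Delta B+O(\delta)$. Since $Y_i\le H_i(\mathbf C_3\cup\mathbf C_4)$, (7.7) gives $\mathbb E[Y_1Y_2]\le C/\ell$.

For the last term, $|U_{4,J}|\le|U_4|$, and $|U_4|/2P=v_s\Delta B+O(\delta)$ by (2.10) and (7.8). Conversely, (2.10) and Lemma 2.1(c) give
$$\frac{\mathbb E|U_{4,J}|}{2P}\ge\mathbb E\Big[\frac{(G_J-G_{J[1,\mathbf C_2]})(u_1,x_1)}{G(u_1,x_1)}\,1_{\mathbf C_2\cap(\mathbf C_3\cup\mathbf C_4)=\emptyset}\Big].$$
The ratio is at most $H_1(\mathbf C_2\cup\mathbf C_3\cup\mathbf C_4)$. So by (7.7), dropping the indicator costs $O(1/\ell)$. By (7.8), what remains is $v_s\Delta B+O(\delta)$. Substituting in (7.9) proves (7.5). $\square$

## Appendix

### A.1 Proof of Lemma 2.1

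These arguments follow [AD21, Appendix A].

(a) Condition on the union $K$ of the clusters meeting $D$. The probability that $K$ contains no source is $\mathbf E^{\emptyset,\emptyset}[f_1f_2]$, where $f_i=G_{\beta[1,K]}(y_i,z_i)/G(y_i,z_i)\in[0,1]$ and $f_i=0$ if $K$ contains $y_i$ or $z_i$. Also $H_i(D)=\mathbf E^{\emptyset,\emptyset}[1-f_i]$. Now use $1-f_1\le1-f_1f_2\le(1-f_1)+(1-f_2)$.

(b), (c) Fix the units of the source clusters, and let $K$ be their vertex set. If they are all $J$-units, their density under a pair of currents with couplings $J$ is
$$\Big\langle\exp\sum_{e\cap K\ne\emptyset}J_e\sigma_e\Big\rangle_{J[1,K]}^{-2},$$
where $\sigma_e$ is the product of the spins at the ends of $e$. By Griffiths' inequality, this increases when $J$ decreases. That proves the first two claims of (c).

For two disjoint clusters, the first has the same weight as under $\mu_J^{y_1z_1,\emptyset}$. Given its vertex set $K$, the second has the weight of a cluster with couplings $J[1,K]$. This gives (b) and the bound on $\Phi_J$.

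(d) By the same formula, the source clusters under couplings $J$ dominate those under $\beta$, restricted to containing only $J$-units. Also $P_J\le P$. So both differences are bounded by the weight, under $\beta$, of the event that $\mathbf C$ contains a unit which is not a $J$-unit. Given the occupied edges and the parities, each edge carries a bounded mean number of units. A union bound and (a) finish the proof. $\square$

### A.2 Proof of Lemma 3.1

**Paths are long.** Let $n\sim\mu_J^S$, $L^{1/4}\le s\le L$ and $V=s^2\ell^{-20}$. Put $\tilde J=(1-1/V)J$. A path with at most $V$ edges consists of $\tilde J$-units with conditional probability at least $1/4$. Add a sourceless current with couplings $\tilde J$ and switch. This gives
$$\mu_J^S[w\leftrightarrow w'\text{ by }\tilde J\text{-units}]\le G_{\tilde J}(w,w')\,\langle\sigma_S\sigma_w\sigma_{w'}\rangle .$$
Let $\|w-w'\|_\infty=s/2$. By (2.1) and (2.5), the first factor is at most $Ce^{-c\ell^9}$. By Griffiths' inequality, the second is at most $\langle\sigma_S\rangle/G(w,w')\le L^3\langle\sigma_S\rangle$.

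Thus, outside an event of measure $e^{-\ell^2}\langle\sigma_S\rangle$, every path of $n$ that starts in $\Lambda_L$ and travels distance $s/2$ visits at least $V$ vertices. Errors of this size survive multiplication by powers of $L$, and we ignore them.

**Backbones.** Let $s'\ge sR_0^{c}$. A passage across a dyadic annulus of radius $s$ visits at least $s^2\ell^{-20}$ vertices. Sum the chain rule over these vertices and divide by their number. This gives the following bounds on the weight of a backbone from $y$ to $z$.

1. If $y,z\in\Lambda_{2s}$ and it leaves $\Lambda_{s'}$, the weight is at most $\ell^Cs'^{-2}$.
2. If $y,z\notin\Lambda_{s'}$ and it enters $\Lambda_s$, the weight is at most $\ell^Cs^2\bar G(y)\bar G(z)$.
3. If $y\in\Lambda_s$ and $z\notin\Lambda_{s'}$, and it returns to $\Lambda_s$ after leaving $\Lambda_{s'}$, the weight is at most $\ell^C(s/s')^2\bar G(z)$.

The third bound and admissibility give (i).

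**Clusters are large.** Condition on the backbone of $n$. What remains of $n$ is sourceless, with couplings $\hat J\le J$. Let $K$ be a cluster of $\hat J$-units of $n+n'$, restricted to an annulus $\mathrm{Ann}(s_0,s_6)$, which crosses that annulus. Here $s_i=s_0(s_6/s_0)^{i/6}$ and $s_6/s_0\ge R_0^c$.

For $s\in\{s_1,s_5\}$, pick $w,w'\in K$ with sup-norms $3s/2$ and $2s$, and switch along a path of $K$ between them. Then $n$ contains a path from $w$ to $w'$. This path stays in $K$ until it leaves $\mathrm{Ann}(s,2s)$. Since paths are long, $K$ has at least $s^2\ell^{-20}$ vertices in $\mathrm{Ann}(s,2s)$, outside an ignorable event.

Hence $K$ contains at least $\ell^{-40}s_1^2s_5^2$ pairs $(w,w')\in\mathrm{Ann}(s_1,2s_1)\times\mathrm{Ann}(s_5,2s_5)$.

**Counting pairs.** If $n'$ is sourceless, switching bounds the expected number of connected pairs by $\sum G(w,w')^2\le Cs_1^4$. So a crossing has probability at most $\ell^C(s_1/s_5)^2\le R_0^{-c}$. This proves (ii) when $S'=\emptyset$, and also the statement about single currents. Together with bounds 1 and 2, it proves (iii).

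Finally let $S'=\{b,y\}$ be radial, and suppose that $K$ meets neither backbone. Then $n'$ contains a crossing of $\mathrm{Ann}(s_2,s_4)$ disjoint from $K$. This crossing survives switching within $K$. The measure of the event is therefore at most
$$\frac{\ell^{40}}{s_1^2s_5^2}\sum_{w,w'}G(w,w')\ \mu_{J'}^{\{b,y,w,w'\}}\big[n'\text{ crosses }\mathrm{Ann}(s_2,s_4)\big].$$
Split according to how the backbone pairs the four sources. The pairings $(by)(ww')$ and $(bw')(wy)$ have weight at most $Cs_5^{-2}G(y)$.

For the pairing $(bw)(w'y)$, a crossing requires one of three things: the first path leaves $\Lambda_{s_2}$, the second path enters $\Lambda_{s_4}$, or the sourceless remainder crosses. By bounds 1 and 2 and the sourceless case, this has weight at most $R_0^{-c}s_1^{-2}G(y)$.

The sum is thus at most $R_0^{-c}G(y)$. A union bound over the fewer than $\ell$ annuli completes the proof. $\square$

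### A.3 Moments of the cluster volume

**Lemma A.1.** *In the proof of Theorem 3.2, $\mathbf E^{ax,\emptyset}[X_j^k]\le C_k(\log\ell)^k$ for every even $k\ge4$. Consequently $\mathbf E[(X_j-\ell^\kappa)_+]$ is negligible.*

*Proof.* Let $\sigma_U=\sigma_{u_1}\cdots\sigma_{u_k}$. Switching gives
$$\mu^{ax,\emptyset}[u_1,\dots,u_k\in\mathbf C]\le\langle\sigma_U\rangle\langle\sigma_U\sigma_a\sigma_x\rangle .$$
Bound both factors by Wick's formula. Each term is a product of two-point functions along a path from $a$ to $x$ and along some cycles, which together visit each $u_i$ once. The last step of the path is at most $2G(a,x)$.

Cover $D_j$ by $O(\ell^{40})$ boxes of side $\tilde s=s\ell^{-10}$, and put $Z=Z(\tilde s)$, so that $\Sigma_j\asymp Zs^2$. First sum over tuples in pairwise non-adjacent boxes. Each vertex on the path costs $CZs^2$. A cycle of length $m$ costs at most $(CZs^2)^m\log\ell$, by bounding two factors in Hilbert–Schmidt norm and the rest in operator norm. These tuples contribute at most $C_k(\log\ell)^k$ to the moment.

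For a single box, the same argument with $G\le C\bar G$ bounds the $k$-th moment of the number of points of $\mathbf C$ in it by $C_k(\tilde s^2\sqrt\ell)^k$. Since $\Sigma_j\ge cs^2/\ell$, summing over the boxes and dividing by $\Sigma_j^k$ gives $O(\ell^{40-18k})$.

Finally, either the tuples in pairwise non-adjacent boxes form a fraction at least $2^{-k}$ of all tuples, or one box contains a fraction at least $c_k$ of $\mathbf C\cap D_j$. The two estimates cover these two cases. $\square$

## References

[Aiz82] M. Aizenman, Geometric analysis of $\varphi^4$ fields and Ising models, *Comm. Math. Phys.* 86 (1982).

[ABF87] M. Aizenman, D. Barsky, R. Fernández, The phase transition in a general class of Ising-type models is sharp, *J. Stat. Phys.* 47 (1987).

[AD21] M. Aizenman, H. Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models, *Ann. of Math.* 194 (2021); corrigendum, 199 (2024).

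[ADS15] M. Aizenman, H. Duminil-Copin, V. Sidoravicius, Random currents and continuity of Ising model's spontaneous magnetization, *Comm. Math. Phys.* 334 (2015).

[AG83] M. Aizenman, R. Graham, On the renormalized coupling constant and the susceptibility in $\varphi^4_4$ field theory and the Ising model in four dimensions, *Nucl. Phys. B* 225 (1983).

[BBS14] R. Bauerschmidt, D. Brydges, G. Slade, Scaling limits and critical behaviour of the 4-dimensional $n$-component $|\varphi|^4$ spin model, *J. Stat. Phys.* 157 (2014).

[CJN23] F. Camia, J. Jiang, C. Newman, Monotonicity of Ursell functions in the Ising model, *Comm. Math. Phys.* 401 (2023); corrected proof in the erratum, arXiv:2611.09151.

[DMPS26] H. Duminil-Copin, A. Markar, R. Panis, G. Slade, A random walk approach to high-dimensional critical phenomena, arXiv:2605.21438.

[DP24] H. Duminil-Copin, R. Panis, New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions, arXiv:2404.05700.

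[GK85] K. Gawędzki, A. Kupiainen, Massless lattice $\varphi^4_4$ theory: rigorous control of a renormalizable asymptotically free model, *Comm. Math. Phys.* 99 (1985).

[HT87] T. Hara, H. Tasaki, A rigorous control of logarithmic corrections in four-dimensional $\varphi^4$ spin systems II, *J. Stat. Phys.* 47 (1987).

[Hut25] T. Hutchcroft, Critical long-range percolation I–III, preprints (2025).

[Law91] G. Lawler, *Intersections of Random Walks*, Birkhäuser (1991).

[LMX26] X. Li, W. Mei, A. Xia, Scaling relations for the three-dimensional Ising model, arXiv:2612.27027.

[New75] C. Newman, Gaussian correlation inequalities for ferromagnets, *Z. Wahrsch. Verw. Gebiete* 33 (1975).

[Pan24] R. Panis, The incipient infinite cluster of the FK-Ising model in dimensions $d\ge3$ and the susceptibility of the high-dimensional Ising model, arXiv:2406.15243.

[Pan26] R. Panis, Mass scaling of the near-critical Ising model in dimensions $d\ge4$, arXiv:2608.24868.

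[Qiu26] Z. Qiu, Universal rotational invariance of two-point functions in cubic lattice models: Ising, Potts and $O(N)$, arXiv:2611.35889.

[ST16] G. Slade, A. Tomberg, Critical correlation functions for the 4-dimensional weakly self-avoiding walk and $n$-component $|\varphi|^4$ model, *Comm. Math. Phys.* 342 (2016).
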